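\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\arcosh}{\mathrm{arcosh}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Card}{\mathrm{Card\,}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{Harer}[lemma]{Harer Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title{Surface bundles with large systoles and large spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
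Thurston proposed to capture the topology of moduli space by increasing the systole. We ask how far the systole can be increased on a whole family of surfaces at once. We prove that every bundle of genus $g$ surfaces over a base of dimension $k=o(g)$ has a fibrewise hyperbolic metric for which all fibres have systole at least $(1-o(1))\ln\frac{g}{k+\sqrt g}$ and first eigenvalue at least $\frac14-o(1)$.

The constant $\frac14$ is optimal, the order of the systole is optimal for $k\leq g^{1-\epsilon}$, and both conclusions fail in dimension $2g-4$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with Teichm\"uller space $\cT_g$, mapping class group $\Mod(S)$ and moduli space $\cM_g$. For $X\in\cT_g$, let $\sys(X)$ be the length of a shortest closed geodesic, and let $\lambda_1(X)$ be the first positive eigenvalue of the Laplacian.

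A {\it surface bundle of genus $g$} is a fibre bundle $E\to B$ with fibre $S$ and structure group $\Diff^+(S)$. A {\it fibrewise hyperbolic metric} is a continuous family of hyperbolic metrics on the fibres $E_b$.

In \cite{Thurston}, Thurston proposed to push $\cT_g$ equivariantly towards the set $\cP_g$ of surfaces filled by their systoles, by making the systole grow. Mathieu \cite{Mathieu} has found, in infinitely many genera, points of $\cP_g$ with only $O(g/\ln g)$ systoles. This is the least possible order \cite{APP}, and it requires systoles of length comparable to $\ln g$. Such surfaces are rare, and one may ask whether they see the topology that Thurston wanted to describe. In concrete terms: can every family of surfaces be deformed until all its members have a large systole?

We show that the answer is yes for all families with $o(g)$ parameters. Moreover, all members of the family can be given a nearly optimal spectral gap at the same time.

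\begin{thm}\label{main}
There is an absolute constant $t_0$ with the following property. Let $g\geq2$ and $k\geq0$ be integers such that
$$t:=\ln\frac{g}{k+\sqrt g}\geq t_0.$$
Then every surface bundle of genus $g$ over a CW complex of dimension at most $k$ admits a fibrewise hyperbolic metric such that every fibre $X$ satisfies
\begin{align}
\sys(X)>t-10\ln t\qquad\text{and}\qquad\lambda_1(X)>\frac14-\frac2t.\label{good}
\end{align}
\end{thm}

There is no hypothesis on the monodromy or on the size of the base. Any single surface satisfies $\sys(X)\leq2\ln(4g-2)$ \cite{Buser} and $\lambda_1(X)\leq\frac14+o(1)$ \cite{Huber}. Hence the first bound has the optimal order for $k\leq g^{1-\epsilon}$, and the second is asymptotically optimal for $k=o(g)$.

For each $\epsilon>0$, Theorem \ref{main} gives $\sys>1/\epsilon$ and $\lambda_1>\frac14-\epsilon$ in a linear range $k\leq c(\epsilon)g$, once $g$ is large. A linear range is the best possible.

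\begin{thm}\label{sharp}
For each $g\geq3$ there is a surface bundle of genus $g$ over a finite complex of dimension $2g-4$ on which every fibrewise hyperbolic metric has a fibre $X$ with
$$\sys(X)\leq4\ln(2+\sqrt3)\qquad\text{and}\qquad\lambda_1(X)\leq\frac4{g-1}.$$
\end{thm}

Theorem \ref{main} can be restated in the language of spines. Let $\cG\subset\cT_g$ be the open set defined by (\ref{good}).

\begin{cor}\label{spine}
Assume that $t\geq t_0$.
\begin{enumerate}
\item[(a)] The set $\cG$ contains a $(k-1)$-connected $\Mod(S)$-invariant complex, on which the action is free and cocompact.
\item[(b)] For every subgroup $\Gamma\subset\Mod(S)$ and every $i\leq k$, the restriction map $H^i(\cT_g/\Gamma,\Q)\to H^i(\cG/\Gamma,\Q)$ is injective.
\end{enumerate}
\end{cor}

For example, the case $k=1$ shows that every mapping class is the monodromy of a loop of surfaces with $\sys\geq(\frac12-o(1))\ln g$ and $\lambda_1\geq\frac14-o(1)$.

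\subsection*{Previous related works}

When the base is a point, these are two classical problems. Buser and Sarnak \cite{BS} obtained $\sys\geq\frac43\ln g-O(1)$ in infinitely many genera, and Cai \cite{Cai} obtained $\sys\geq\ln g-12\ln\ln g$ in every large genus. Surfaces with $\lambda_1\to\frac14$ were found by Hide and Magee \cite{HM}. Anantharaman and Monk \cite{AM} showed that they are typical for the Weil--Petersson measure, and we use the quantitative form of this result due to Hide, Macera and Thomas \cite{HMT}.

For families, one knows that $\cT_g$ retracts equivariantly onto $\{\sys\geq\epsilon\}$ when $\epsilon$ is small, see \cite{JW}. That argument stops at a universal constant, because longer systoles can cross and fill. The systole function has critical points of bounded height and of index $o(g)$ or arbitrarily small compared with $g$, see \cite{FB} for the precise statement. We know of no earlier result giving an unbounded systole, or a uniform spectral gap, for arbitrary families.

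Two points remain open. For small $k$, our constant $\frac12$ in front of $\ln g$ is weaker than the constants known for a single surface. We also do not determine the best systole when $k$ lies between $g^{1-o(1)}$ and $2g-4$.

\subsection*{Idea of the proof}

We replace the systole by a better behaved function. For a connected subsurface $Z$, let $p(Z)$ be half the length of its boundary and let $r(Z)$ be the rank of $\pi_1(Z)$. For an annulus, $p/r$ is the length of the core geodesic. Systoles can cross, but the key Lemma \ref{key} shows that the boundaries of two minimizers of $p/r$ inside a proper subsurface $V$ never cross. So Thurston's strategy works for the function $\min p/r$. If $\partial V$ is long enough, the metrics on $V$ with $\min p/r\geq L$ form a contractible set.

Next we fix one random surface $X_0$. We show that every small part of $X_0$ lies in a small subsurface $V$ which has a long boundary and a wide collar, and that $V$ can be chosen to grow with the part. Changing the metric of $X_0$ inside $V$ produces a contractible set of surfaces satisfying (\ref{good}). These sets grow with $V$.

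Finally, using Harer's arc complexes, we show that a bundle over a $k$-dimensional base can be trivialized locally so that, near each point, the changes of trivialization are supported near a fixed small graph and $4k$ further edges of a triangulation of $X_0$. The fibrewise metric is then built one simplex at a time.

The ratio $p/r$ is modelled on the slopes used in reduction theory \cite{Grayson}, and the choice of $V$ imitates Hrushovski's self-sufficient closure \cite{Hrushovski}. The estimate on $X_0$ extends those of Mirzakhani \cite{Mirzakhani} and of Monk and Thomas \cite{MT}. The last step is a statement of higher generation, in the spirit of \cite{AH}.

\section{Conventions}

The letter $C$ denotes absolute constants, which may change from line to line. Length is denoted by $\ell$. Diffeomorphisms and embeddings of surfaces preserve the orientation. We refer to \cite{Buser} for standard facts on hyperbolic surfaces.

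For a surface $F$, let $\cT(F)$ be the space of isotopy classes of hyperbolic metrics on $F$. A diffeomorphism $\phi:S\to F$ induces a homeomorphism $\phi_*:\cT_g\to\cT(F)$, which depends only on the isotopy class of $\phi$. For a surface bundle $E\to B$, the spaces $\cT(E_b)$ therefore form a flat bundle over $B$. The fibres of $E$ over a simplex $\sigma$ are canonically identified up to isotopy, and we write $E_\sigma$ for any of them.

By \cite{EE}, the identity component of $\Diff^+(S)$ is contractible, and the hyperbolic metrics on $S$ form a principal bundle over $\cT_g$ under this group. This has two consequences.
\begin{enumerate}
\item[(a)] Every continuous section $b\mapsto X_b\in\cT(E_b)$ comes from a fibrewise hyperbolic metric.
\item[(b)] Every surface bundle over a $k$-dimensional CW complex is pulled back from the universal bundle over the $k$-skeleton of a $K(\Mod(S),1)$.
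\end{enumerate}
Since $\Mod(S)$ has a classifying space with finite skeleta, we may always assume that $B$ is a finite simplicial complex.

\section{Pieces of a hyperbolic surface}

\subsection{Definitions}

A {\it piece} is a compact connected subsurface $Z\subsetneq S$ with no null-homotopic boundary curve. Pieces, and inclusions between them, are considered up to isotopy. The {\it rank} of $Z$ is
$$r(Z)=1-\chi(Z)\geq1.$$
If $Z\subset Z'$, then $r(Z)\leq r(Z')$.

For $X\in\cT_g$, let $p_X(Z)$ be half the sum of the lengths of the geodesics homotopic to the boundary curves of $Z$. Given a real number $L>0$, set
$$\delta_X(Z)=p_X(Z)-L\,r(Z).$$
For an annulus around a simple closed geodesic $c$, we have $\delta_X=\ell(c)-L$.

A piece is {\it full} if no component of its complement is an annulus. If $r(Z)\leq2g-2$, adding to $Z$ its complementary annuli gives a full piece, the {\it hull} of $Z$. The hull has the same rank as $Z$, and it has a smaller $p_X$ unless $Z$ is already full. A full piece containing $Z$ contains its hull.

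A full piece $Z$ has a {\it geodesic model} $Z_X\subset X$. This is a simple closed geodesic if $Z$ is an annulus, and we then set $\partial Z_X=Z_X$. Otherwise it is an embedded subsurface with geodesic boundary. An inclusion of full pieces gives an inclusion of their models.

If $K\subset X$ is a finite union of geodesic segments and polygons, let $\per(K)$ be the limit of the boundary lengths of its thin regular neighbourhoods. Thus each edge is counted once for each of its two sides which lies outside $K$. We have $\per(Z_X)=2p_X(Z)$ and
\begin{align}
\per(K\cup K')+\per(K\cap K')=\per(K)+\per(K').\label{modular}
\end{align}

\subsection{Some preparatory lemmas}

\begin{lemma}\label{area}
Let $A$ be a compact connected subsurface with piecewise smooth boundary, lying in $X$ or in a covering of $X$. If $A$ is a disc, then $\Area(A)\leq\ell(\partial A)$. If no boundary curve of $A$ is null-homotopic, then
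$$|\Area(A)+2\pi\chi(A)|\leq\ell(\partial A).$$
\end{lemma}

\begin{proof}
The first assertion is the isoperimetric inequality of the hyperbolic plane.

For the second, deform $A$ until its boundary is geodesic. Its area becomes $-2\pi\chi(A)$. The homotopy of each boundary curve $c$ lifts to the annular covering associated with $c$. In Fermi coordinates, the area form of this covering is $d(\sinh\rho\,d\theta)$. The form $\sinh\rho\,d\theta$ has norm at most $1$ and vanishes on the core geodesic. By Stokes' formula, the signed area swept out by $c$ is at most $\ell(c)$ in absolute value.
\end{proof}

Let $V$ be a full piece. An {\it outer arc} of $V_X$ is a geodesic arc whose ends lie on $V_X$ and whose interior misses $V_X$.

\begin{lemma}\label{arc}
Let $a$ be a simple outer arc of $V_X$. A regular neighbourhood $U$ of $V_X\cup a$ is a piece of rank $r(V)+1$, and
$$\delta_X(U)\leq\delta_X(V)+\ell(a)-L.$$
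\end{lemma}

\begin{proof}
The components of $X\setminus V_X$ have negative Euler characteristic, and $a$ is an essential arc in one of them. Cutting along $a$ creates no disc, so $U$ is a piece. We have $\chi(U)=\chi(V)-1$ and $p_X(U)\leq p_X(V)+\ell(a)$.
\end{proof}

\subsection{The key lemma}

The function $\delta_X$ is not submodular in general, since a union of two pieces may enclose small discs. Long outer arcs prevent this.

\begin{lemma}\label{key}
Let $V,Z$ be full pieces whose models meet. Assume that every outer arc of $V_X$ contained in $\partial Z_X$ has length at least $L$. Set
$$s=r(V)+r(Z)+4p_X(Z)/L,$$
and assume that either $s\leq2g-2$, or $V$ and $Z$ lie in a full piece $V'$.

Let $U$ be a regular neighbourhood of $V_X\cup Z_X$ together with its complementary discs. Let $Z_1,\ldots,Z_j$ be regular neighbourhoods of the non-contractible components of $V_X\cap Z_X$. Then:
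\begin{enumerate}
\item[(a)] $U$ and the $Z_i$ are pieces, $r(U)\leq s$, and $U\subset V'$ in the second case;
\item[(b)] we have
$$\delta_X(U)+\sum_i\delta_X(Z_i)\leq\delta_X(V)+\delta_X(Z);$$
\item[(c)] this inequality is strict if $\partial V_X$ and $\partial Z_X$ cross.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $N=V_X\cup Z_X$ and $M=V_X\cap Z_X$, so that
$$\chi(N)+\chi(M)=\chi(V)+\chi(Z).$$
Let $b\geq1$ be the number of components of $M$, and let $d$ be the number of complementary discs of $N$.

The components of $M$ are locally convex, hence $\pi_1$-injective. So the $Z_i$ are pieces, and $\sum r(Z_i)=b-\chi(M)$.

Each contractible component of $M$ contains a point where $\partial V_X$ and $\partial Z_X$ cross. Each such point is an end of an outer arc of $V_X$ contained in $\partial Z_X$, and there are at most $2p_X(Z)/L$ of these arcs. Hence $\chi(M)\leq4p_X(Z)/L$, and
$$1-\chi(U)=1-\chi(N)-d\leq s.$$
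In the first case, this shows that $U\neq S$. In the second case, the complementary discs of $N$ lie in $V'_X$, so $U\subset V'$. This proves (a).

The same equalities give
\begin{align}
r(U)+\sum_ir(Z_i)=r(V)+r(Z)+b-1-d\geq r(V)+r(Z)-d.\label{ranks}
\end{align}
A complementary disc of $N$ is a geodesic polygon whose sides lie alternately on $\partial V_X$ and on $\partial Z_X$. There are no geodesic bigons, so at least two of its sides lie on $\partial Z_X$. These sides are outer arcs of $V_X$. Hence the perimeter of the disc is greater than $2L$. By (\ref{modular}), we get
\begin{align}
p_X(U)+\sum_ip_X(Z_i)\leq\frac{\per(N)+\per(M)}2-dL=p_X(V)+p_X(Z)-dL.\label{perims}
\end{align}
Assertion (b) follows from (\ref{ranks}) and (\ref{perims}).

If $d>0$, then (\ref{perims}) is strict. If $d=0$ and the boundaries cross, then some boundary curve of $N$ has a corner. It is strictly longer than its geodesic, so (\ref{perims}) is again strict. This proves (c).
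\end{proof}

\section{The spaces $\cY(V)$}

In this section, we fix $X_0\in\cT_g$ and a full piece $V$ which is not an annulus.

Let $\cT(V)\subset\cT_g$ be the set of all $X$ such that $X\setminus V_X$ and $X_0\setminus V_{X_0}$ are isometric as marked surfaces. It is diffeomorphic to a Euclidean space. Its Fenchel--Nielsen coordinates are the lengths and twists of a pants decomposition of $V$, together with the twists along $\partial V$. Set
$$\cY(V)=\{X\in\cT(V)\mid\delta_X(Z)\geq0\text{ for all pieces }Z\subset V\}.$$
Both sets are invariant under the group $\Mod(V)\subset\Mod(S)$ of mapping classes supported in $V$.

\subsection{Contractibility}

\begin{lemma}\label{contractible}
Assume that $\delta_{X_0}(V)>0$ and that all boundary geodesics of $V_{X_0}$ are longer than $L$. Then $\cY(V)$ is nonempty and contractible.
\end{lemma}

\begin{proof}
For $X\in\cT(V)$, let $\mu(X)$ be the minimum of $p_X(Z)/r(Z)$ over all pieces $Z\subset V$. We call the minimizers {\it tight}. They are full. Since the ranks are bounded, $\mu$ is locally the minimum of finitely many smooth functions. We have $\cY(V)=\{\mu\geq L\}$.

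We claim that the boundaries of two tight pieces $Z,Z'$ do not cross. To see this, define $\delta_X$ with $\mu(X)$ in place of $L$. Then $\delta_X\geq0$ on all pieces of $V$, and $\delta_X(Z)=\delta_X(Z')=0$. By Lemma \ref{arc}, the outer arcs of $Z_X$ contained in $\partial Z'_X$ have length at least $\mu(X)$. If the boundaries crossed, Lemma \ref{key}(c) would give a piece of $V$ with $\delta_X<0$. This proves the claim.

Now let $\mu(X)\leq L$. By hypothesis, neither $V$ nor an annulus around a component of $\partial V$ is tight. So each tight piece has a boundary curve which is not peripheral in $V$. By the claim, all these curves are disjoint or equal, so their lengths are part of a system of Fenchel--Nielsen coordinates on $\cT(V)$. Increasing these lengths gives a tangent vector $\xi$ at $X$ such that
\begin{align}
\xi\cdot p(Z)>0\quad\text{for every tight piece }Z.\label{ascent}
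\end{align}

Condition (\ref{ascent}) is convex in $\xi$ and open in $(X,\xi)$, and $\Mod(V)$ acts properly. An invariant partition of unity therefore gives a smooth invariant vector field on $\cT(V)$ which satisfies (\ref{ascent}) on $\{\mu\leq L\}$.

Every simple closed geodesic of $V_X$ has length at least $\mu(X)$. By Mumford's compactness criterion, each set $\{\epsilon\leq\mu\leq L\}$ is compact modulo $\Mod(V)$. So along a flow line starting in $\{\mu<L\}$, the function $\mu$ increases at a rate bounded below until it reaches $L$. Since $\mu$ crosses the level $L$ at a positive rate, the hitting time is continuous. Thus $\cT(V)$ deformation retracts onto $\cY(V)$.
\end{proof}

\subsection{Systole and first eigenvalue}

We say that $V$ is {\it isolated} if all outer arcs of $V_{X_0}$ have length at least $L$. The same then holds in every $X\in\cT(V)$.

\begin{lemma}\label{geometry}
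Assume that $V$ is isolated, and let $X\in\cY(V)$.
\begin{enumerate}
\item[(a)] Every simple closed geodesic which meets $V_X$ has length at least $L$.
\item[(b)] We have
$$\lambda_1(X)\geq\min\Big(\lambda_1(X_0),\ \frac14-\frac\pi{2L}\Big)-\frac{\pi^2}{L^2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
A simple closed geodesic which meets $V_X$ either is the core of an annulus of $V$, or contains an outer arc. This proves (a).

Let $\widehat X$ be the covering of $X$ with fundamental group $\pi_1(V)$. It consists of $V_X$ with funnels attached. We claim that every compact smooth domain $A\subset\widehat X$ satisfies
$$\Area(A)\leq(1+\pi/L)\,\ell(\partial A).$$
We may assume that $A$ is connected, and we may fill in its complementary discs. If $A$ is a disc, Lemma \ref{area} applies. Otherwise $A$ is isotopic to a piece $Z\subset V$. Then $Lr(Z)\leq p_X(Z)\leq\ell(\partial A)/2$, and Lemma \ref{area} gives
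$$\Area(A)\leq\ell(\partial A)+2\pi r(Z)\leq(1+\pi/L)\,\ell(\partial A).$$
By Cheeger's inequality, the bottom of the spectrum of $\widehat X$ is at least
$$\frac14\Big(1+\frac\pi L\Big)^{-2}\geq\frac14-\frac\pi{2L}.$$

For $x\in X$, set $\theta(x)=\frac\pi L\min\big(d(x,V_X),\frac L2\big)$. For a smooth function $f$ on $X$, set $f_1=f\cos\theta$ and $f_2=f\sin\theta$. Then $f^2=f_1^2+f_2^2$ and
\begin{align}
\int|\nabla f|^2=\int|\nabla f_1|^2+\int|\nabla f_2|^2-\int|\nabla\theta|^2f^2.\label{IMS}
\end{align}
Since $V$ is isolated, the open $L/2$-neighbourhood of $V_X$ lifts isometrically to $\widehat X$. So $f_1$ can be viewed as a compactly supported function on $\widehat X$. The function $f_2$ vanishes on $V_X$, so it can be viewed as a function on $X_0$.

On the hyperplane $\{f\mid\int f_2=0\}$, Formula (\ref{IMS}) therefore bounds the Rayleigh quotient from below by the right side of (b). The min-max principle concludes the proof.
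\end{proof}

\section{A surface $X_0$ of genus $g$}

From now on, $t$ is as in Theorem \ref{main} and is larger than a suitable absolute constant. We set
$$q=k+\sqrt g=ge^{-t},\qquad L=t-9\ln t,\qquad m=qt^2,\qquad m'=qt^4.$$
Note that $t\leq\frac12\ln g$, so $g$ is large. Note also that $m'/g$ is small.

\subsection{Weil--Petersson random surfaces}

Let $\Vol_{h,n}(x)$ be the Weil--Petersson volume of the moduli space of surfaces of genus $h$ with boundary lengths $x=(x_1,\ldots,x_n)$. Write $\Vol_{h,n}=\Vol_{h,n}(0)$ and $|x|=\sum x_i$. Besides Mirzakhani's integration formula, we use the following facts from \cite{Mirzakhani}.

\begin{enumerate}
\item[(M1)] $\Vol_{h,n}(x)$ is a polynomial of degree $6h-6+2n$ with nonnegative coefficients, and $\Vol_{h,n}(x)\leq e^{|x|/2}\Vol_{h,n}$.
\item[(M2)] Uniformly in $h$ and $n$, we have $(2h-2+n)\Vol_{h,n}\leq C\,\Vol_{h,n+1}$ and $\Vol_{h-1,n+4}\leq\Vol_{h,n+2}$.
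\item[(M3)] We have $\Vol_{g-1,2}\leq C\,\Vol_{g,0}$, and $\Vol_{h,2}\leq C^h(2h)!$ for $h\geq1$.
\item[(M4)] There is $c_0>0$ such that, for large $g$, the following holds with probability at least $\frac12$: the systole and the Cheeger constant are at least $c_0$, and all separating simple closed geodesics are longer than $\ln g$.
\end{enumerate}
We also use the main theorem of \cite{HMT}: for some $c>0$, we have $\lambda_1\geq\frac14-O(g^{-c})$ with probability tending to $1$.

Let $\cB(X)$ be the set of pieces $Z$ with connected complement such that $r(Z)\leq m'$ and $p_X(Z)<(L+1)r(Z)$. These pieces are full.

\begin{lemma}\label{moment}
The expected value of $\sum_{Z\in\cB(X)}r(Z)$ is at most $q/t^4$.
\end{lemma}

\begin{proof}
Consider the pieces with connected complement which have genus $h$, have $n$ boundary curves, and have rank $r$, where $2\leq r\leq m'$. They form one orbit under $\Mod(S)$. Set $j=r-1=2h-2+n$, and let $h'$ be the genus of the complement. By the integration formula, the expected number of them in $\cB(X)$ is at most
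\begin{align}
\frac C{\Vol_{g,0}}\int_{|x|\leq2(L+1)r}\Vol_{h,n}(x)\,\Vol_{h',n}(x)\,x_1\cdots x_n\,dx.\label{integral}
\end{align}
On the domain of integration we have $|x|\leq2tr$. So (M1) gives
\begin{align*}
\Vol_{h,n}(x)&\leq t^{3j-n}\,\Vol_{h,n}(x/t)\leq t^{3j-n}e^r\,\Vol_{h,n},\\
\Vol_{h',n}(x)&\leq e^{(L+1)r}\,\Vol_{h',n}.
\end{align*}
The integral of $x_1\cdots x_n$ is at most $(2tr)^{2n}/(2n)!\leq t^{2n}e^{2r}$.

Since $2h'-2+n=2g-2-j\geq g$, facts (M2) and (M3) give
$$\Vol_{h',n}\leq(C/g)^j\,\Vol_{h',n+j}\leq(C/g)^j\,\Vol_{g-1,2}\leq(C/g)^j\,\Vol_{g,0}.$$
They also give $\Vol_{h,n}\leq C\,\Vol_{\lceil j/2\rceil,2}\leq(Cj)^j$. As $3j+n\leq4r$, the quantity (\ref{integral}) is at most
$$C^rt^{4r}e^{Lr}(m'/g)^{r-1}.$$
This bound also holds for nonseparating annuli, where $r=1$, because $\Vol_{g-1,2}(x,x)\leq Ce^x\,\Vol_{g,0}$.

There are at most $r+1$ orbits of rank $r$, and $t^4e^Lm'/g=1/t$. Hence the expected value in the statement is at most
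$$\frac g{m'}\sum_{r\geq1}\Big(\frac Ct\Big)^r\leq\frac g{qt^4}\leq\frac q{t^4},$$
where the last step uses $g\leq q^2$.
\end{proof}

By Markov's inequality, there is a surface $X_0$ which has the properties listed in (M4) and satisfies
\begin{align}
\lambda_1(X_0)\geq\frac14-\frac1{t^2},\qquad\sum_{Z\in\cB(X_0)}r(Z)\leq q.\label{X0}
\end{align}
We fix it, identify it with $S$, and write $p$, $\delta$, $\cB$ for $p_{X_0}$, $\delta_{X_0}$, $\cB(X_0)$.

\subsection{The bad pieces}

A piece $Z$ is {\it bad} if $r(Z)\leq m$ and $\delta(Z)<r(Z)$.

\begin{lemma}\label{bad}
Every bad piece is contained in a member of $\cB$.
\end{lemma}

\begin{proof}
Replacing a bad piece $Z$ by its hull, we may assume that it is full. Its model has area at most $2\pi m$ and perimeter at most $2tm$. By the Cheeger bound, the complementary components which have at most half of the total area have total area at most $2tm/c_0$. This is small compared with $g$. So exactly one complementary component has more than half of the area.

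Let $Z'$ be the complement of that component. It is a piece containing $Z$, and its complement is connected. We have $p(Z')\leq p(Z)$ and $r(Z)\leq r(Z')\leq Ctm\leq m'$. Hence $Z'\in\cB$.
\end{proof}

\subsection{A triangulation of $X_0$}

In our triangulations of surfaces, loops and multiple edges are allowed.

\begin{lemma}\label{triangulation}
The surface $X_0$ has a geodesic triangulation $\Delta$ whose edges have length at most $Ct$, and a set $I_0$ of at most $Cq$ edges, such that:
\begin{enumerate}
\item[(a)] $I_0$ is a connected graph containing all vertices of $\Delta$;
\item[(b)] a regular neighbourhood of $I_0$ has genus at least $q+1$;
\item[(c)] every simple closed geodesic shorter than $L+1$ has nonzero algebraic intersection with some cycle of $I_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Balls of radius $c_0/2$ have area bounded below. By the Cheeger bound, the area of a ball then grows at exponential rate at least $c_0$, until it reaches half of the total area. So for some $\rho\leq Ct$, all balls of radius $\rho$ have area at least $4\pi g/q$.

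A maximal $2\rho$-separated set therefore has at most $q$ points. Its Delaunay cells lift to convex polygons inscribed in circles of radius at most $2\rho$. Cutting them along diagonals gives $\Delta$.

Choose a spanning tree of $\Delta$. Each remaining edge closes a cycle, and these cycles span $H_1(S,\Q)$. Their intersection matrix is alternating of rank $2g$, so it has a nonsingular principal submatrix of size $2\lceil q\rceil+2$. Adding the corresponding edges to the tree gives (a) and (b).

A simple closed geodesic shorter than $L+1$ is nonseparating by (M4), so its annulus lies in $\cB$. By (\ref{X0}), there are at most $q$ such geodesics. Adding one edge for each of them gives (c).
\end{proof}

\section{The pieces $V_I$}

In this section, $I$ and $I'$ denote sets of at most $4k$ edges of $\Delta$.

\subsection{The pieces $R_I$}

Join the model of each member of $\cB$ to a vertex of $\Delta$ by a geodesic segment of length at most $Ct$. Let $K_I$ be the union of these models, of these segments, and of the edges in $I_0\cup I$. It is connected. By (\ref{X0}) and Lemma \ref{triangulation}, we have
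$$\Area(K_I)\leq2\pi q\qquad\text{and}\qquad\per(K_I)\leq Cqt.$$

Take a thin regular neighbourhood of $K_I$ and add its complementary discs. By the first part of Lemma \ref{area}, the result has area at most $Cqt$. So it is not the whole surface, and it is a piece. By the second part, its rank is at most $Cqt$. Let $R_I$ be its hull. There is thus a number $\Lambda\leq Cqt$, independent of $I$, such that
$$r(R_I)\leq\Lambda,\qquad p(R_I)\leq\Lambda,\qquad10\Lambda\leq m\leq2g-2.$$

The piece $R_I$ grows with $I$, and it has two further properties.
\begin{enumerate}
\item[(R1)] The model of $R_I$ contains every closed geodesic which is homotopic into a bad piece.
\item[(R2)] A piece containing $R_I$ is not bad, and its boundary geodesics have length at least $L+1$.
\end{enumerate}
Indeed, (R1) follows from Lemma \ref{bad}. By the same lemma, bad pieces have rank at most $q$, whereas $r(R_I)>q$ by Lemma \ref{triangulation}(b). Finally, a boundary curve of a piece has zero algebraic intersection with the cycles of that piece, so Lemma \ref{triangulation}(c) gives the rest of (R2).

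\subsection{The closure of $R_I$}

Among the pieces of rank at most $m$ which contain $R_I$, consider those for which $\delta$ is minimal. They exist, because only finitely many pieces have $p$ below a given bound. Let $V_I$ be one of least rank among them.

\begin{lemma}\label{closure}
\begin{enumerate}
\item[(a)] The piece $V_I$ is full and isolated, and
$$r(V_I)\leq\delta(V_I)\leq\Lambda.$$
\item[(b)] If $I\subset I'$, then $V_I\subset V_{I'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every minimizer is full, since otherwise its hull would have a smaller $\delta$. By (R2), the piece $V_I$ is not bad, so
$$r(V_I)\leq\delta(V_I)\leq\delta(R_I)\leq\Lambda.$$
A shortest outer arc of $V_I$ is simple. If it were shorter than $L$, Lemma \ref{arc} would contradict the minimality of $\delta(V_I)$. This proves (a).

Set $V=V_I$ and $V'=V_{I'}$. By (a), we have $p(V)\leq(L+1)\Lambda$, hence
$$r(V')+r(V)+4p(V)/L\leq10\Lambda\leq m.$$
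Since $V'$ is isolated, Lemma \ref{key} applies to the pair $(V',V)$. It gives pieces $U$ and $Z_i$ with
$$\delta(U)+\sum_i\delta(Z_i)\leq\delta(V')+\delta(V).$$
The piece $U$ contains $R_{I'}$ and has rank at most $m$. So $\delta(U)\geq\delta(V')$.

One component of the intersection of the two models contains the model of $R_I$. Say that it corresponds to $Z_1$. Every other non-contractible component is locally convex, so it contains a closed geodesic outside the model of $R_I$. By (R1), the pieces $Z_i$ with $i\geq2$ are not bad, and so $\delta(Z_i)>0$.

It follows that $\delta(Z_1)\leq\delta(V)$. Since $R_I\subset Z_1\subset V$, the piece $Z_1$ is also a minimizer. It is therefore full, and $r(Z_1)=r(V)$ by the choice of $V$. So $V\setminus Z_1$ is a union of annuli, and these are boundary collars because $Z_1$ is full. Thus $V=Z_1\subset V'$.
\end{proof}

\subsection{The spaces $\cY_I$}

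Set $\cY_I=\cY(V_I)$.

\begin{thm}\label{spaces}
\begin{enumerate}
\item[(a)] The space $\cY_I$ is nonempty and contractible.
\item[(b)] Every $X\in\cY_I$ satisfies (\ref{good}).
\item[(c)] If $I\subset I'$, then $\cY_I\subset\cY_{I'}$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (a) follows from Lemma \ref{contractible}, whose hypotheses hold by Lemma \ref{closure}(a) and (R2).

Set $V=V_I$ and let $X\in\cY_I$. A simple closed geodesic which misses $V_X$ has the same length as in $X_0$. By (R1), its annulus is not bad, so its length is at least $L+1$. Together with Lemma \ref{geometry}(a), this gives $\sys(X)\geq L>t-10\ln t$. By Lemma \ref{geometry}(b) and (\ref{X0}), we also have
$$\lambda_1(X)\geq\frac14-\frac\pi{2L}-\frac{\pi^2}{L^2}>\frac14-\frac2t.$$
This proves (b).

Set $V'=V_{I'}$. By Lemma \ref{closure}(b), we have $X\in\cT(V)\subset\cT(V')$. It remains to show that $\delta_X(Z)\geq0$ for every piece $Z\subset V'$, and we may assume that $Z$ is full.

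If $Z_X$ misses $V_X$, then $\delta_X(Z)=\delta(Z)$, which is positive by (R1). Otherwise we apply Lemma \ref{key} to $(V,Z)$ on the surface $X$, and get
$$\delta_X(Z)\geq\big(\delta_X(U)-\delta_X(V)\big)+\sum_i\delta_X(Z_i),$$
where $V\subset U\subset V'$ and $Z_i\subset V$. The sum is nonnegative because $X\in\cY(V)$. The boundary curves of $U$ and of $V$ are homotopic into the complement of $V$, so they have the same lengths in $X$ as in $X_0$. The first term is therefore $\delta(U)-\delta(V)$. It is nonnegative by the minimality of $\delta(V)$. This proves (c).
\end{proof}

\section{Harer Theorem and local trivializations}

This section is purely topological. For a set $I$ of edges, consider the subcomplex of $\Delta$ formed by the edges in $I_0\cup I$ and by the triangles whose sides all lie in $I_0\cup I$. Let $G_I\subset\Mod(S)$ be the group of mapping classes supported in a regular neighbourhood of this subcomplex. When $\Card I\leq4k$, this neighbourhood lies in $R_I$, so
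\begin{align}
G_I\subset\Mod(V_I).\label{support}
\end{align}

\begin{thm}\label{trivializations}
Let $E\to B$ be a surface bundle of genus $g$ over a finite simplicial complex of dimension at most $k$. After subdividing $B$, one can attach to each simplex $\rho$ a set $I(\rho)$ of at most $4k$ edges, and a nonempty set $\Phi(\rho)$ of isotopy classes of diffeomorphisms $S\to E_\rho$, such that:
\begin{enumerate}
\item[(a)] if $\rho'\subset\rho$, then $I(\rho')\subset I(\rho)$ and $\Phi(\rho')\subset\Phi(\rho)$;
\item[(b)] if $\phi,\phi'\in\Phi(\rho)$, then $\phi^{-1}\phi'\in G_{I(\rho)}$.
\end{enumerate}
\end{thm}

The proof occupies the rest of the section. It rests on the following special case of \cite[Theorem 1.4]{Harer}. A gap in the original proof is repaired in \cite{Wahl}.

\begin{Harer}\label{harer}
Let $F$ be a compact connected oriented surface of genus $\gamma$, with two distinct marked points on $\partial F$. Consider the simplicial complex whose simplices are the isotopy classes of systems of arcs joining these points, with disjoint interiors and connected complement. This complex is $(2\gamma-2)$-connected.
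\end{Harer}

We only use that this complex is $(\gamma-2)$-connected.

\subsection{A highly connected complex}

Choose a small disc $D_v$ inside each triangle $v$ of $\Delta$. For each edge $e\notin I_0$, choose an arc $a_e$ which crosses $e$ once and joins the discs on its two sides. We take these arcs pairwise disjoint. For a set $J$ of triangles, let $\cE(J)$ be the set of edges outside $I_0$ which are not sides of a triangle in $J$.

Let $F$ be a closed oriented surface of genus $g$, equipped with disjoint embeddings $D_v\to F$ for all $v\notin J$. Let $e\in\cE(J)$. An {\it arc of type $e$} is an arc in the complement of the open discs of $F$ which has the same ends as $a_e$. It is taken up to isotopy in this complement, with fixed ends.

A {\it system} $c$ consists of a nonempty finite set $c_e$ of arcs of type $e$, for each $e\in\cE(J)$. We require that all these arcs can be drawn with disjoint interiors and connected complement. The systems are the cells of a regular cell complex $P$. The cell $c$ is the product of the simplices with vertex sets $c_e$, so
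$$\dim c=\sum_e(\Card c_e-1).$$

We will use the following change of coordinates. Suppose that one arc of type $e$ is given for each $e$ in a subset of $\cE(J)$, and that these arcs are disjoint with connected complement. Then some diffeomorphism $S\to F$ extends the embeddings of the discs and sends each corresponding $a_e$ to the given arc.

Indeed, such a map exists between regular neighbourhoods of the discs and arcs. The complement in $F$ is connected by hypothesis. The complement in $S$ is connected by Lemma \ref{triangulation}(a). The two complements have the same boundary and the same Euler characteristic, so the map extends.

\begin{lemma}\label{connected}
The $k$-skeleton of $P$ is $(k-1)$-connected.
\end{lemma}

\begin{proof}
Let $h\geq k+1$ be the genus of a regular neighbourhood of $I_0$. Number the elements of $\cE(J)$ as $e_1,e_2,\ldots$, and define $P_i$ like $P$, using only the types $e_1,\ldots,e_i$. We show by induction that $P_i$ is $(h-2)$-connected. The complex $P_0$ is a point.

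Consider the projection $P_i\to P_{i-1}$, and let $c$ be a $d$-cell of $P_{i-1}$. Over the interior of $c$, the projection is a product. Its fibre $A_c$ is the complex of Theorem \ref{harer}, for the surface cut along $c$ and the two ends of $a_{e_i}$.

Cut first along one arc of each type. By the change of coordinates, the resulting surface contains a copy of the neighbourhood of $I_0$, so it has genus at least $h$. Each of the $d$ remaining cuts lowers the genus by at most one. Hence $A_c$ is $(h-d-2)$-connected, this condition being empty if $d\geq h$.

The mapping cylinder of the projection is obtained from $P_i$ by attaching, for each cell $c$ in order of increasing dimension, the contractible space $c\times\mathrm{Cone}(A_c)$ along the join $\partial c*A_c$. This join is $(h-2)$-connected. So the projection is an $(h-1)$-connected map, which completes the induction.
\end{proof}

For a cell $c$ of $P$, let $I(c)$ be the set of edges $e\notin I_0$ such that $e\notin\cE(J)$ or $\Card c_e>1$. We have
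\begin{align}
\Card I(c)\leq3\,\Card J+\dim c.\label{count}
\end{align}
Consider the diffeomorphisms $S\to F$ which extend the embeddings of the discs and which send $a_e$ to the unique arc in $c_e$, for all $e\notin I_0\cup I(c)$. Let $\Phi(c)$ be the set of their isotopy classes. It is nonempty, by the change of coordinates.

Two elements $\phi,\phi'\in\Phi(c)$ have representatives which agree near these discs and arcs. The complement of a neighbourhood of these discs and arcs is a regular neighbourhood of the union of the edges in $I_0\cup I(c)$ and the triangles in $J$. Therefore
\begin{align}
\phi^{-1}\phi'\in G_{I(c)}.\label{coset}
\end{align}

The sets $I(c)$ and $\Phi(c)$ grow with $c$. Moreover, if $J\subset J'$, we can forget the discs indexed by $J'\setminus J$ and the arcs which end on them. This gives an order-preserving {\it forgetful map} on systems, which does not raise the dimension. The remaining arcs stay distinct, since their complement is connected. So $I(c)$ and $\Phi(c)$ also grow under forgetful maps.

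\subsection{Families of discs}

A surface bundle need not have a section. However, a few discs can be given up at each point of the base.

\begin{lemma}\label{discs}
After subdividing $B$, there are subcomplexes $B_v$, indexed by the triangles of $\Delta$, and continuous families of embeddings $D_v\to E_b$ for $b\in B_v$, such that:
\begin{enumerate}
\item[(a)] the discs in each fibre are disjoint;
\item[(b)] for each simplex $\sigma$, the set $J(\sigma)=\{v\mid\sigma\not\subset B_v\}$ has at most $k$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $B$ linearly in some $\R^N$. We treat the triangles $v$ one after the other. For each $v$, we choose a cubical grid $H_v$ of hyperplanes. Over the intersection of $B$ with each closed cube of this grid, we choose a section of $E$, with a framing of the tangent planes to the fibres along it. We require this section to avoid the sections chosen for all earlier triangles.

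This is possible as soon as $H_v$ is fine enough, because the earlier sections form a compact set which meets each fibre in finitely many points. We also translate each $H_v$ generically. As $\dim B\leq k$, no point of $B$ then lies on $k+1$ of the grids.

Let $B_v$ be the complement in $B$ of a thin open polyhedral neighbourhood of $H_v$. By compactness, we can assume that each point of $B$ lies outside at most $k$ of the $B_v$. We now have a framed section over each compact set $B_v$, and these sections are disjoint. We thicken them to small disjoint discs, and we subdivide $B$ so that the $B_v$ are subcomplexes.
\end{proof}

\subsection{Proof of Theorem \ref{trivializations}}

Over a simplex $\sigma$, the bundle $E$ together with the discs $D_v$ for $v\notin J(\sigma)$ is trivial. So the complexes $P$ of its fibres are canonically identified. Let $P_\sigma$ be the barycentric subdivision of their $k$-skeleton. For $\tau\subset\sigma$, we have $J(\tau)\subset J(\sigma)$, and hence a simplicial forgetful map $P_\tau\to P_\sigma$. These maps are compatible with composition.

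By induction on $\dim\sigma$, we construct a subdivision of $\sigma$ and a simplicial map $f_\sigma:\sigma\to P_\sigma$. On each proper face $\tau$, we require it to be the composition of $f_\tau$ with the forgetful map. This prescribes $f_\sigma$ on $\partial\sigma$. It extends to $\sigma$ by Lemma \ref{connected} and relative simplicial approximation.

Let $\rho$ be a simplex of the resulting subdivision of $B$, and let $\sigma$ be the smallest original simplex which contains it. Then $f_\sigma(\rho)$ is a chain of cells. Let $c$ be its largest cell, and set $I(\rho)=I(c)$ and $\Phi(\rho)=\Phi(c)$.

By (\ref{count}) and Lemma \ref{discs}(b), we have $\Card I(\rho)\leq4k$. Assertion (a) holds because $I(c)$ and $\Phi(c)$ grow with $c$ and under forgetful maps. Assertion (b) is (\ref{coset}). \qed

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{main}}

As explained in Section 1, we may assume that $B$ is a finite simplicial complex. Apply Theorem \ref{trivializations}. For each simplex $\rho$, choose $\phi\in\Phi(\rho)$ and set
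$$\cY_\rho=\phi_*\big(\cY_{I(\rho)}\big)\subset\cT(E_\rho).$$
By Theorem \ref{trivializations}(b) and (\ref{support}), this set does not depend on $\phi$. By Theorem \ref{spaces}(a), it is nonempty and contractible. If $\rho'\subset\rho$, we can use the same $\phi$ for both simplices, and Theorem \ref{spaces}(c) gives $\cY_{\rho'}\subset\cY_\rho$.

We build a continuous section $b\mapsto X_b\in\cT(E_b)$ which sends each simplex $\rho$ into $\cY_\rho$, by induction on the dimension. Once it is defined on $\partial\rho$, it sends $\partial\rho$ into the contractible set $\cY_\rho$, so it extends to $\rho$.

This section comes from a fibrewise hyperbolic metric. By Theorem \ref{spaces}(b), all fibres satisfy (\ref{good}). \qed

\subsection{Proof of Corollary \ref{spine}}

Let $B$ be a finite simplicial complex of dimension $k$, homotopy equivalent to the $k$-skeleton of a $K(\Mod(S),1)$. The associated $\Mod(S)$-covering $\widetilde B$ is $(k-1)$-connected. Theorem \ref{main}, applied to the universal bundle, gives an equivariant map $\widetilde B\to\cG$.

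The composition $\widetilde B/\Gamma\to\cG/\Gamma\to\cT_g/\Gamma$ induces on rational cohomology the natural map $H^i(\Gamma,\Q)\to H^i(\widetilde B/\Gamma,\Q)$. This map is injective for $i\leq k$, which proves (b).

The points of $\cT_g$ with nontrivial stabilizer have codimension at least $2g-4>k$, and $2k<6g-6$. Since $\cG$ is open, a small equivariant perturbation turns $B\to\cG/\Mod(S)$ into an embedding which avoids the images of these points. Its preimage in $\cG$ is a copy of $\widetilde B$, which proves (a). \qed

\subsection{Proof of Theorem \ref{sharp}}

The hyperelliptic locus is closed in $\cM_g$ and has complex codimension $g-2$. Its class in
$$H^{2g-4}(\cM_g,\Q)=H^{2g-4}(\Mod(S),\Q)$$
is nonzero. Indeed, the tautological class $\kappa_{g-2}$ is a multiple of it \cite{Looijenga}, and $\kappa_{g-2}$ pairs nontrivially with the product of the two top Chern classes of the Hodge bundle, a product which vanishes on the boundary of $\overline{\cM}_g$ \cite{Faber}.

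Let $B$ be the $(2g-4)$-skeleton of a $K(\Mod(S),1)$ with finite skeleta. The hyperelliptic class restricts to a nonzero class on $B$. A fibrewise hyperbolic metric on the universal bundle over $B$ gives a map $B\to\cM_g$ which induces this restriction. Hence its image meets the hyperelliptic locus.

Let $X$ be a hyperelliptic fibre. Consider the open discs of radius $\arcosh(2)=\ln(2+\sqrt3)$ around its $2g+2$ Weierstrass points. If they were embedded and disjoint, their total area would be $4\pi(g+1)>\Area(X)$. So either there is an essential loop of length at most $2\,\arcosh(2)$, or a geodesic arc of at most this length joins two distinct Weierstrass points. Such an arc and its image under the hyperelliptic involution form a closed geodesic. In both cases, $\sys(X)\leq4\ln(2+\sqrt3)$.

Finally, $X$ has a holomorphic map of degree two to the sphere. The Yang--Yau inequality \cite{YY} gives $\lambda_1(X)\Area(X)\leq16\pi$, that is, $\lambda_1(X)\leq4/(g-1)$. \qed

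\end{document}
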